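\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bn}{\mathbf n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fG}{\mathfrak G}
\newcommand{\oW}{\overline{\mathcal W}}
\newcommand{\M}{\mathsf M}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Ad}{Ad}
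\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Multiplication of Kac-Moody affine Grassmannian slices]{Coproducts for quiver Coulomb branches and multiplication of Kac-Moody affine Grassmannian slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In finite type, the product in the loop group induces multiplication maps between affine Grassmannian slices. In general Kac-Moody type the slices are defined only as Coulomb branches of quiver gauge theories, and there is no loop group in the definition.

We construct the multiplication for every quiver. Our main result is a canonical coproduct from a quantized Coulomb branch to a completed tensor product of two smaller ones, defined over the polynomial ring in $\hbar$ and all masses. Its classical limit converges to a holomorphic Poisson map on an open subset of the product of two slices. For Dynkin quivers this map is algebraic and recovers the loop group product. The coproduct is coassociative up to an explicit associator, which makes category $\cO$ monoidal for every quiver.
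\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kac-Moody affine Grassmannian slices}
To a quiver with dimension vector $\bv$ and framing vector $\bw$, Braverman, Finkelberg and Nakajima \cite{BFN1} attach an affine Poisson variety, the Coulomb branch, together with a quantization $A(\bv,\bw)$. If the quiver has no loops, then $\bv$ and $\bw$ encode coweights $\lambda\ge\mu$ of a symmetric Kac-Moody algebra, and the Coulomb branch is denoted $\oW^\lambda_\mu$. In type ADE it is a generalized slice in the affine Grassmannian \cite{BFN2}. In the other types it serves as the definition of such a slice \cite{Fin}.

Every structure that the finite type slices inherit from the loop group therefore has to be rebuilt in Kac-Moody type. Muthiah and Weekes \cite{MW} did this for the closed embeddings between slices. The goal of this paper is to do it for the group law.

\subsection{Multiplication of slices in finite type}
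In type ADE, multiplying loops and projecting back to the slice gives a morphism \cite[\S 2(vi)]{BFN2}
\begin{equation}\label{eq:mult}
\oW^{\lambda'}_{\mu'}\times\oW^{\lambda''}_{\mu''}\longrightarrow\oW^{\lambda'+\lambda''}_{\mu'+\mu''}.
\end{equation}
It is quantized by the coproduct for shifted Yangians \cite{FKPRW,KPW}, and it was recently proved that this coproduct descends to the quantized Coulomb branches \cite[Theorem 2]{KLLPW}.

The map \eqref{eq:mult} is hard to see from the Coulomb branch side. It does not respect the integrable systems on its source and target. There is a natural map to the Coulomb branch of a Levi subgroup, given by localization, but that map has poles. Nor can one simply prescribe the images of the generators, the \emph{fundamental monopole operators} (FMOs), without a complete set of relations among them; see \cite[Problem 1.3]{MW}.

\subsection{The coproduct}
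Our quivers may have loops and multiple edges, and $A(\bv,\bw)$ includes a mass parameter for each edge and each framing line. It contains the commutative algebra $\Lambda$ of the integrable system, and the simplest FMOs $E_i$ and $F_i$ at each vertex $i$.

\begin{Theorem}\label{thm:A}
Let $\bv=\bv'+\bv''$ and $\bw=\bw'+\bw''$. For every quiver there is a homomorphism
\[
\Delta:A(\bv,\bw)\longrightarrow A(\bv',\bw')\,\wh\otimes\,A(\bv'',\bw'')
\]
of algebras over the polynomial ring in $\hbar$ and the masses, with
\[
\Delta(f)=f+\cdots\quad(f\in\Lambda),\qquad \Delta(E_i)=E_i\otimes1+\cdots,\qquad\Delta(F_i)=1\otimes F_i+\cdots.
\]
It is determined by these leading terms and one normalization, and it is injective for all values of the parameters.
\end{Theorem}

The completion is taken with respect to the topological degree in the second factor, and the dots stand for terms of higher degree. See Theorem \ref{thm:main} and Proposition \ref{prop:char} for the precise statements.

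We obtain $\Delta$ by conjugating the localization map by a series $J$ that cancels its poles. In this way $\Delta$ is automatically a homomorphism, and no relations are needed. For pure gauge theory, $J$ diagonalizes a Toda Hamiltonian. For a quiver, we twist the Toda solution by the Gamma class of part of the matter and take a Birkhoff factorization. This can be done in two ways, and the main point is that they agree.

\subsection{Multiplication of slices in Kac-Moody type}
The degree in the second factor defines an action of $\CC^\times$ on the product of the two Coulomb branches.

\begin{Theorem}\label{thm:B}
At $\hbar=0$ the series $\Delta(a)$ converge on an analytically open subset $\mathcal U$ of the product. Every compact set is moved into $\mathcal U$ by all sufficiently small $q\in\CC^\times$. In particular, in every symmetric Kac-Moody type there is a holomorphic Poisson map with Zariski dense image
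\[
\oW^{\lambda'}_{\mu'}\times\oW^{\lambda''}_{\mu''}\ \supseteq\ \mathcal U\longrightarrow\oW^{\lambda'+\lambda''}_{\mu'+\mu''}.
\]
For a Dynkin quiver the series are finite, also for $\hbar\neq0$, and this map is \eqref{eq:mult} up to a choice of signs.
\end{Theorem}

This combines Theorems \ref{thm:finite}, \ref{thm:conv} and \ref{thm:loop}. The completion and the open set cannot be removed for all quivers: for the Jordan quiver, $\Delta$ produces the Calogero--Sutherland Hamiltonian, which has a pole (Example \ref{ex:jordan}).

\subsection{Associators and category $\cO$}
Already in finite type, the shifted coproduct fails to be coassociative \cite{FKPRW}. Our construction controls this failure.

\begin{Theorem}[Theorems \ref{thm:assoc} and \ref{thm:O} in the main text]\label{thm:C}
For every quiver, $\Delta$ is coassociative up to an associator satisfying the pentagon identity. For fixed edge masses, the sum of the categories $\cO$ of all its quantized Coulomb branches is a monoidal category, and Gelfand--Tsetlin characters are multiplicative.
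\end{Theorem}

\subsection{Previous work}
The pure gauge case of Theorem \ref{thm:A} is the coproduct for the quantum Toda lattice \cite{FKPRW}. For Dynkin quivers, a coproduct on quantized Coulomb branches is given by \cite{FKPRW,KLLPW}. We compare with the finite type theory only at $\hbar=0$. Tensor products for shifted Yangians of finite type are studied in \cite{HZ}, and Zhang \cite{Zh} found associators for special triples of modules.

Beyond finite type there are coproducts on affine Yangians \cite{GNW}, on Maulik--Okounkov Yangians \cite{MO}, and on antidominantly shifted Yangians of quivers with potential \cite{COZZ}. Shifted Yangians and doubled Hall algebras map onto quiver Coulomb branches \cite{Wee,JN,BT}. To our knowledge, none of these coproducts was known to descend to the Coulomb branches, and there was no analogue of \eqref{eq:mult}.

Several ideas in the proof are borrowed. Gautam, Toledano Laredo and Wendlandt \cite{GTLW} showed that the standard coproduct of a finite type Yangian is conjugate to the Drinfeld coproduct, by a twist that tends to $1$ at infinity. We recover the matter theory from two copies of the pure theory following Teleman \cite{Tel}. The combination of a Gamma class with a Birkhoff factorization is modelled on Coates and Givental \cite{CG}.

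\subsection{Outline of the paper}
In \S\ref{sec:2} we recall the description of Coulomb branches by difference operators and set up the completions. In \S\ref{sec:3} we construct $\Delta$. In \S\ref{sec:4} we study its classical limit, and in \S\ref{sec:5} its associativity. Appendix \ref{sec:A} treats pure gauge theory.

\subsection{Notation}
We work over $\CC$. The quiver has vertex set $I$ and arrow set $\Omega$. We write $|\bv|=\sum_iv_i$, $\{a,b\}=\hbar^{-1}[a,b]$ and $\Ad(U)a=UaU^{-1}$.

\section{Coulomb branches and difference operators}\label{sec:2}

\subsection{Difference operators}
Fix a set $X=\bigsqcup_{i\in I}X_i$ of size $\bv$ and a set of variables $Z=\bigsqcup_{i\in I}Z_i$ of size $\bw$. We call $i$ the \emph{color}. The \emph{masses} are the $z\in Z$ and further variables $m_a$ for $a\in\Omega$. Put
\[
R=\CC[\hbar,m_a,z],\qquad P=R[w_x:x\in X],\qquad K=\operatorname{Frac}P,\qquad\Lambda=P^{\fS},
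\]
where $\fS$ is the group of color-preserving permutations of $X$. Let
\[
D=\bigoplus_{d\in\ZZ^X}Ku^d,\qquad u^df(w)=f(w+\hbar d)u^d .
\]
The \emph{support} of $\sum a_du^d$ is the set of $d$ with $a_d\neq0$. We write $\eps_x$ for the standard basis of $\ZZ^X$, and $u_x=u^{\eps_x}$.

For a linear form $\xi\in P$, define $\xi(d)$ by $\xi(w+\hbar d)=\xi+\hbar\xi(d)$. Define $[\xi]_n$ for $n\in\ZZ$ by $[\xi]_0=1$ and $[\xi]_{n+1}=(\xi+n\hbar)[\xi]_n$. If $\xi$ takes integer values on $\ZZ^X$, then
\[
\theta_\xi(u^d)=[\xi]_{\xi(d)}\,u^d
\]
defines a left $K$-linear algebra automorphism of $D$. Formally it is conjugation by a Gamma function. These automorphisms commute with each other.

\subsection{Fundamental monopole operators}
Let $\Xi$ be the set of \emph{weights}
\[
w_y-w_x+m_a\quad(a:i\to j,\ x\in X_i,\ y\in X_j,\ x\neq y),\qquad w_x-z\quad(x\in X_i,\ z\in Z_i).
\]
Every weight involves a mass, and no two are proportional modulo $\hbar$. Put
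\[
\theta=\prod_{\xi\in\Xi}\theta_\xi,\qquad\eu(d)=\prod_{\xi\in\Xi:\ \xi(d)<0}[\xi]_{\xi(d)}^{-1}\in P .
\]
Let $\mathbf 0\le\bn\le\bv$. Fix a subset of $X$ of size $\bn$ and a polynomial $f\in P$ invariant under its stabilizer. The FMOs are
\begin{equation}\label{eq:FMO}
\M^\pm_\bn(f)=\sum_{\Gamma}\frac{f|_\Gamma\ \eu(\pm1_\Gamma)}{\prod\big(\pm(w_x-w_y)\big)}\,u^{\pm1_\Gamma}.
\end{equation}
Here $\Gamma$ runs over the subsets of size $\bn$, $1_\Gamma$ is the indicator vector, $f|_\Gamma$ is the corresponding translate of $f$, and the product is over $x\in\Gamma$ and $y\notin\Gamma$ of the same color. Let $E_x$ and $F_x$ be the terms of $\M^+$ and $\M^-$ with $\Gamma=\{x\}$ and $f=1$. For a polynomial $g(t)$ put
\[
E_i(g)=\sum_{x\in X_i}g(w_x)E_x,\qquad F_i(g)=\sum_{x\in X_i}F_x\,g(w_x),\qquad E_i=E_i(1),\quad F_i=F_i(1).
\]

Localization and forgetting matter embed $A=A(\bv,\bw)$ in $D^{\fS}$ \cite[Appendix A]{BFN2}; we have absorbed shifts by $\hbar/2$ into the masses. We use two known facts about the image.
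\begin{itemize}
\item[(C1)] The algebra $A$ is generated by the FMOs, and $A/\hbar A$ is a finitely generated commutative domain. See \cite[\S\S5--6]{BFN1} and \cite{Wee}.
\item[(C2)] For dominant $\gamma\in\ZZ^X$ let $c_\gamma=\prod[\alpha]_{\alpha(\gamma)}^{-1}$, the product over the roots $\alpha=w_x-w_y$ with $\alpha(\gamma)>0$. For every $f\in P^{\fS_\gamma}$ there is an element of $A$ whose coefficient at $u^\gamma$ is $f\eu(\gamma)c_\gamma$, and which is supported on the orbits of dominant coweights $\le\gamma$. Letting $\gamma$ vary and $f$ run through a $\Lambda$-basis of $P^{\fS_\gamma}$ gives a $\Lambda$-basis of $A$. This is the filtration by Schubert varieties, written in terms of localization \cite[\S 6(i)]{BFN1}.
\end{itemize}
We note three consequences of (C2). If $\gamma$ is maximal among the dominant coweights in the support of $a\in A$, then $a_\gamma\in P^{\fS_\gamma}\eu(\gamma)c_\gamma$. We have $K\otimes_\Lambda A=D$. Finally, $A$ stays embedded in the difference operators when $\hbar$ and the masses are specialized. Specializing all of them to zero gives $\CC[\oW^\lambda_\mu]$.

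Let $A_0$ be the algebra of the \emph{pure} theory, defined over the same ring $R$ but with $\Xi$ empty. The next lemma is a quantized form of Teleman's description \cite{Tel}.

\begin{Lemma}\label{lem:glue}
We have $A=A_0\cap\theta^{-1}(A_0)$.
\end{Lemma}

\begin{proof}
We have $\theta(\eu(d)u^d)=\eu^+(d)u^d$, where $\eu^+(d)=\prod_{\xi(d)>0}[\xi]_{\xi(d)}$. So an FMO of $A$ and its image under $\theta$ are both FMOs of $A_0$, which gives one inclusion.

Conversely, let $a$ and $\theta(a)$ lie in $A_0$, and let $\gamma$ be a maximal dominant coweight in their common support. Then $a_\gamma=fc_\gamma$, where both $f$ and $f\eu^+(\gamma)/\eu(\gamma)$ are polynomials. Since $\eu^+(\gamma)$ and $\eu(\gamma)$ are coprime, $\eu(\gamma)$ divides $f$. Subtract an element of $A$ given by (C2), and use induction.
\end{proof}

\subsection{Blocks}
Fix ordered decompositions $X=X^1\sqcup\dots\sqcup X^k$ and $Z=Z^1\sqcup\dots\sqcup Z^k$ into \emph{blocks}. We use superscripts for objects attached to a block, or primes when $k=2$. Let
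\[
B=A^1\otimes\dots\otimes A^k\subset D,
\]
the tensor product over $\CC[\hbar,m_a]$. Let $B_0$ be its pure version, $\fS_B=\prod_j\fS^j$ and $\Lambda_B=P^{\fS_B}$.

Write $\Xi=\Xi_+\sqcup\Xi_B\sqcup\Xi_-$. A weight is in $\Xi_B$ if its two variables from $\{w_x\}\cup Z$ are in the same block, and in $\Xi_+$ if the one with positive sign is in the later block. Accordingly $\theta=\theta_+\theta_B\theta_-$. The facts (C1) and (C2) hold for $B$ with the weights $\Xi_B$, so
\begin{equation}\label{eq:glueB}
B=B_0\cap\theta_B^{-1}(B_0).
\end{equation}

Let $\partial_j$ be the derivation of $D$ that translates all the $w_x$ and $z$ of block $j$ simultaneously. By \eqref{eq:FMO} it preserves $B$ and is locally nilpotent on it. Call a linear form \emph{admissible} if it involves some $w_x$ and is not killed by all of $\partial_2,\dots,\partial_k$. Let $\cS\subset\Lambda_B$ be the multiplicative set generated by the products $\prod_{s\in\fS_B}s(\ell)$ with $\ell$ admissible, and put $B_\cS=\cS^{-1}B\subset D$. The lemmas about $B$ in this section apply equally to $B_0$.

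\begin{Lemma}\label{lem:ore}
\textup{(a)} Let $\Sigma\subset\ZZ^X$ be finite and $\fS_B$-stable. Let $T$ be the left $K$-linear operator $u^d\mapsto t_du^d$ for $d\in\Sigma$, where $(t_d)$ is an $\fS_B$-equivariant family of products of admissible forms. If $T$ preserves the elements of $B_\cS$ supported in $\Sigma$, then so does $T^{-1}$.

\textup{(b)} $B_\cS$ is a subalgebra of $D$, closed under $\{\ ,\ \}$.
\end{Lemma}

\begin{proof}
The operator $T$ is annihilated by $\prod_d(t-t_d)\in\Lambda_B[t]$, whose constant term is invertible in $\cS^{-1}\Lambda_B$. This proves (a). For (b), apply (a) to right multiplication by $f\in\cS$, and use $\{f^{-1},b\}=-f^{-1}\{f,b\}f^{-1}$.
\end{proof}

\subsubsection{Partial fractions}
Fix $\partial=\partial_j$; when $k=2$ we always take $\partial=\partial_2$. Let $\tau_\sigma=\exp(\sigma\partial)$ be translation by a new variable $\sigma$. The \emph{order} of $a\in D$ is the degree of $\tau_\sigma a$ at $\sigma=\infty$. Partial fractions give a decomposition into subalgebras
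\[
D=D^+\oplus D^-,\qquad a=a^++a^-,
\]
where $\tau_\sigma a^+$ is a polynomial in $\sigma$ and $a^-$ has negative order. Call a prime divisor of $\Spec P$ \emph{moving} if it is not invariant under $\tau_\sigma$. Then $a\in D^+$ if and only if its coefficients have no moving poles. Note that $B[\hbar^{-1}]\subset D^+$.

\begin{Lemma}\label{lem:pf}
\textup{(a)} If $k=2$ and $a\in B_\cS$, then $\tau_\sigma a\in B((\sigma^{-1}))$ and $a^+\in B$.

\textup{(b)} For any $k$, an element of $B_\cS$ that lies in $D^+$ for each of $\partial_2,\dots,\partial_k$ lies in $B$.
\end{Lemma}

\begin{proof}
Let $a=f^{-1}b$, where $b\in B$ and no linear factor of $f\in\cS$ is killed by $\partial$. Then $\tau_\sigma b\in B[\sigma]$, and $\tau_\sigma f\in\Lambda_B[\sigma]$ has a nonzero scalar as leading coefficient. So $\tau_\sigma a\in B((\sigma^{-1}))$. Its polynomial part is $\tau_\sigma a^+$, and setting $\sigma=0$ gives $a^+\in B$. This proves (a). For (b), factor the denominator as $f_2\cdots f_k$, where no factor of $f_j\in\cS$ is killed by $\partial_j$, and remove the $f_j$ one at a time by the same argument.
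\end{proof}

\subsubsection{Completions}
Let $\cC\subset\ZZ^X$ be the monoid generated by the $\eps_y-\eps_x$, where $x$ and $y$ have the same color and $y$ is in a later block than $x$. Grade $D$ by
\[
\deg u^d=\sum_j(j-1)\sum_{x\in X^j}d_x .
\]
The degree is positive on $\cC\setminus0$. Let $\wh D$ be the algebra of formal sums $\sum a_du^d$ supported in finitely many translates of $\cC$. The part $a_n$ of degree $n$ of such a sum lies in $D$. Let $\wh B$ consist of the sums with all $a_n\in B$, and define $\wh B_\cS$, $\wh B_0$, $\wh B_{0,\cS}$ and $\wh D^\pm$ in the same way. For $k=2$, the algebra $\wh B$ is the completed tensor product of Theorem \ref{thm:A}.

Let $\fG$ be the group of all $U\in\wh D$ with $U-1$ supported in $\cC\setminus0$. Let $\fG^\pm$ be the subgroups where $U-1\in\wh D^\pm$. By induction on the degree, every $U\in\fG$ has a unique \emph{Birkhoff factorization}
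\[
U=U^+U^-,\qquad U^\pm\in\fG^\pm .
\]
Let $\GG(B)\subset\fG$ consist of the elements $\exp(\eta/\hbar)$ with $\eta\in\wh B$ supported in $\cC\setminus0$. It is a group by the Baker--Campbell--Hausdorff formula. It acts on $\wh B$ by $\Ad(\exp(\eta/\hbar))=\exp\{\eta,\cdot\}$, and this makes sense at $\hbar=0$. Define $\GG(B_\cS)$, $\GG(B_0)$ and $\GG(B_{0,\cS})$ similarly.

For $k=2$, Lemma \ref{lem:pf} splits the Lie algebra $B_{0,\cS}$ as the sum of the subalgebras $B_0$ and $B_{0,\cS}\cap D^-$. Therefore
\begin{equation}\label{eq:birk}
U\in\GG(B_{0,\cS})\quad\Longrightarrow\quad U^+\in\GG(B_0),\quad U^-\in\GG(B_{0,\cS}).
\end{equation}

\subsection{Levi restriction}
Let $\delta_0$ be the product of the $\theta_\beta$ over all $\beta=w_x-w_y$, where $x$ and $y$ have the same color and $y$ is in a later block. Put
\[
\delta=\theta_+\delta_0 .
\]
This is a normalized form of the Levi restriction in \cite[\S 4.2]{MW}, and it plays the role of the Drinfeld coproduct. It is a product over pairs of blocks, so it is strictly coassociative. Directly from \eqref{eq:FMO},
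\begin{equation}\label{eq:lead}
\delta(E_x)=E^1_x\quad(x\in X^1),\qquad\delta(F_x)=F^k_x\quad(x\in X^k).
\end{equation}

\begin{Lemma}\label{lem:delta}
We have $\delta(A)\subset B_\cS$ and $\delta_0(A_0)\subset B_{0,\cS}$. The automorphisms $\theta_+^{\pm1}$ and $\theta_-^{\pm1}$ preserve $B_{0,\cS}$.
\end{Lemma}

\begin{proof}
Apply the automorphism in question to an FMO, and group the terms by the $\fS_B$-orbit of $\Gamma$. Each group is a sum of products of FMOs of the blocks, except that the dressings are rational, with products of admissible forms as denominators. An element of $\cS$ clears these denominators.
\end{proof}

\section{The coproduct}\label{sec:3}

Unless stated otherwise, $k=2$ in this section and the next. Put
\[
h=\tfrac12\sum_{x\in X}w_x(w_x-\hbar),\qquad\ell_d=\sum_xd_xw_x+\tfrac\hbar2\sum_xd_x(d_x-1).
\]
Then $\{u^d,h\}=\ell_du^d$ and $\partial\ell_d=\deg u^d$.

\begin{Theorem}[Elaborated version of Theorem \ref{thm:A}]\label{thm:main}
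There is a unique $J\in\fG^-$ such that $J\delta(A)J^{-1}\subset\wh D^+$. It lies in $\GG(B_\cS)$, and
\[
\Delta=\Ad(J)\circ\delta
\]
maps $A$ into $\wh B$. The map $\Delta$ is injective after any specialization of $\hbar$ and the masses.
\end{Theorem}

The starting point is the pure case, which we prove in Appendix \ref{sec:A}.

\begin{Proposition}\label{prop:pure}
There is $J_0\in\GG(B_{0,\cS})$ such that $\Delta_0=\Ad(J_0)\circ\delta_0$ maps $A_0$ into $B_0$. Its coefficients do not involve the masses, and their moving poles lie on hyperplanes $\ell_d+n\hbar=0$ with $d\in\cC\setminus0$ and $n\in\ZZ$.
\end{Proposition}

\subsection{Constructing the twist}
Call the divisors $\xi+n\hbar=0$ with $n\in\ZZ$ the \emph{hyperplanes of} the weight $\xi$. They are moving exactly when $\xi\in\Xi_\pm$. Put
\[
J_1=\theta_+(J_0),\qquad J_2=\theta_-^{-1}(J_0).
\]
Both lie in $\GG(B_{0,\cS})$ by Lemma \ref{lem:delta}.

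An element $d\in\cC$ is $\le0$ on $X'$ and $\ge0$ on $X''$. So $\xi(d)\ge0$ for $\xi\in\Xi_+$, and $\xi(d)\le0$ for $\xi\in\Xi_-$. Hence $\theta_+$ and $\theta_-^{-1}$ multiply $u^d$ by polynomials. Since $J_0$ does not involve the masses, $J_1$ and $J_2$ have no poles on the hyperplanes of any weight.

\begin{Lemma}\label{lem:key}
The element $\Theta=J_2\,\theta_B(J_1)^{-1}$ lies in $\fG^+$.
\end{Lemma}

\begin{proof}
By the preceding remarks, $\Theta$ has no poles on the hyperplanes of $\Xi_\pm$. On the other hand
\[
\Theta=\theta_-^{-1}\big(J_0\,\theta(J_0)^{-1}\big).
\]
So it suffices to show that all moving poles of $J_0\theta(J_0)^{-1}$ lie on hyperplanes of weights. We do this by expanding at large mass.

Substitute $m_a\mapsto m_a+\nu$ and $z\mapsto z-\nu$, where $\nu$ is a new variable. This replaces each weight $\xi$ by $\xi+\nu$ and fixes $J_0$. Choose polynomials $b_r$ over $\CC[\hbar^{\pm1}]$ with $b_r(t+\hbar)-b_r(t)=t^r$, and put
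\[
\mathsf g=\exp\Big(\sum_{\xi\in\Xi}\sum_{r\ge1}\frac{(-1)^{r-1}b_r(\xi)}{r\,\nu^r}\Big)\in\Lambda[\hbar^{-1}][[\nu^{-1}]].
\]
After the substitution, $\theta(u^d)$ becomes $\nu^{\sum_\xi\xi(d)}\,\mathsf g^{-1}u^d\mathsf g$. The form $\sum_\xi\xi$ is $\fS$-invariant, so the exponent vanishes for $d\in\cC$. Thus the expansion of $J_0\theta(J_0)^{-1}$ in $\nu^{-1}$ is
\[
J_0\,\mathsf g^{-1}J_0^{-1}\,\mathsf g=\Delta_0(\mathsf g^{-1})\,\mathsf g\ \in\ B_0[\hbar^{-1}][[\nu^{-1}]].
\]
Its coefficients have no moving poles.

Now let $c\in K$ be a coefficient of $J_0\theta(J_0)^{-1}$. Choose a product $e$ of forms $\xi+n\hbar$, $\xi\in\Xi$, such that the denominator of $ec$ does not involve the masses. After the substitution, $ec$ is a polynomial in $\nu$. By the expansion above, its coefficients have no moving poles. Setting $\nu=0$, we find that $ec$ has no moving poles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, except uniqueness]
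Let $a\in A$. By Lemma \ref{lem:glue}, both $a$ and $\theta(a)$ lie in $A_0$. Consider
\begin{align*}
a_{(1)}&=J_1\,\delta(a)\,J_1^{-1}=\theta_+\big(\Delta_0(a)\big),\\
a_{(2)}&=J_2\,\theta_B(\delta(a))\,J_2^{-1}=\theta_-^{-1}\big(\Delta_0(\theta(a))\big).
\end{align*}
The right-hand sides show that both lie in $B_{0,\cS}$. They also show that the moving poles of $a_{(1)}$ lie on hyperplanes of $\Xi_+$, and those of $a_{(2)}$ on hyperplanes of $\Xi_-$. But
\[
a_{(2)}=\Theta\,\theta_B(a_{(1)})\,\Theta^{-1},
\]
and neither $\theta_B^{\pm1}$ nor $\Theta^{\pm1}$ introduces moving poles. The two families of hyperplanes have no member in common, so $a_{(1)}$ and $a_{(2)}$ have no moving poles. By Lemma \ref{lem:pf} they lie in $B_0$.

Define $J=J_1^-$. The automorphism $\theta_B$ commutes with $\tau_\sigma$ and preserves $D^\pm$. So
\[
J_2=\big(\Theta\,\theta_B(J_1^+)\big)\cdot\theta_B(J)
\]
is the Birkhoff factorization of $J_2$, and $\theta_B(J)=J_2^-$. Therefore
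\[
\Delta(a)=(J_1^+)^{-1}a_{(1)}J_1^+,\qquad\theta_B(\Delta(a))=(J_2^+)^{-1}a_{(2)}J_2^+ .
\]
By \eqref{eq:birk}, both lie in $\wh B_0$. Applying \eqref{eq:glueB} in each degree gives $\Delta(a)\in\wh B$.

In the same way, $\eta=\hbar\log J$ and $\theta_B(\eta)$ lie in $\wh B_{0,\cS}$. Clearing denominators in each degree and applying \eqref{eq:glueB} gives $J\in\GG(B_\cS)$.

Admissible forms stay nonzero under any specialization of $\hbar$ and the masses. So $\delta$ specializes to an automorphism, and $\exp\{\eta,\cdot\}$ specializes to a map that preserves terms of lowest degree. This gives injectivity.
\end{proof}

\subsection{Rigidity}
Uniqueness in Theorem \ref{thm:main} follows from the next lemma, because $\fG^+\cap\fG^-=\{1\}$. We allow three blocks for later use.

\begin{Lemma}\label{lem:rigid}
Let $k\in\{2,3\}$ and let $\partial$ be any $\partial_j$. Suppose that $U_{(1)},U_{(2)}\in\fG$ both conjugate $\delta(A)$ into $\wh D^+$. Then $U_{(2)}U_{(1)}^{-1}\in\fG^+$.
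\end{Lemma}

\begin{proof}
Multiplying $U_{(2)}$ on the left by an element of $\fG^+$, we may assume that $U=U_{(2)}U_{(1)}^{-1}$ lies in $\fG^-$. We must show that $U=1$. Suppose not, and let $V\in D^-$ be the nonzero term of $U-1$ of lowest degree.

Compare the two images of $E_i(t^l)$. By \eqref{eq:lead}, we get $[V,E^1_i(t^l)]\in D^+$ for all $i$ and $l\ge0$. Now $\tau_\sigma E_i^1(t^l)$ is either $E_i^1(t^l)$ or $E_i^1((t+\sigma)^l)$. If $\tau_\sigma V$ commutes with $E_i^1(t^r)$ for all $r<l$, then
\[
\tau_\sigma[V,E^1_i(t^l)]=[\tau_\sigma V,E^1_i(t^l)].
\]
The left side is a polynomial in $\sigma$ and the right side vanishes at $\sigma=\infty$, so both are zero. By induction, $V$ commutes with all $E^1_i(g)$. In the same way it commutes with all $F^k_i(g)$.

Put $\kappa_j(d)=\sum_{x\in X^j}d_x$. Each nonzero $\kappa_1$-homogeneous component of $V$ commutes with all $E_i^1(g)$. Multiply it by a power of $\hbar$ so that it has a nonzero limit at $\hbar=0$. The limit Poisson commutes with all the functions $\sum_{x\in X_i^1}w_x^lE^1_x$. By the confluent Vandermonde determinant, the differentials of these functions generically span the $dw_x$ and $dE^1_x$ for $x\in X^1$. So the limit Poisson commutes with these $w_x$, and hence does not involve $u_x$ for $x\in X^1$.

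Thus $\kappa_1$ vanishes on the support of $V$, and so does $\kappa_k$ by the same argument. Since $\sum_j\kappa_j=0$ on $\cC$ and $k\le3$, all the $\kappa_j$ vanish there. This contradicts $\deg V>0$.
\end{proof}

We can now characterize $\Delta$ without reference to $J$.

\begin{Proposition}\label{prop:char}
The map $\Delta$ is the only $R$-algebra homomorphism $\varphi:A\to\wh B$ such that:
\begin{enumerate}
\item $\varphi(f)-f$ is supported in $\cC\setminus0$ for all $f\in\Lambda$;
\item $\varphi(E_i)-E_i'$ has only terms of degree $\ge1$, and $\varphi(F_i)-F_i''$ only terms of degree $\ge0$;
\item $\varphi(h)-h$ is killed by $\partial$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The map $\Delta$ satisfies (1) and (2) by construction. Since $\eta$ has negative order, $\{\eta,h\}$ has order $\le0$, and hence so does $\Delta(h)-h$. As this element lies in $\wh D^+$, it is killed by $\partial$.

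Conversely, given $\varphi$, solve $Uh=\varphi(h)U$ for $U\in\fG$ degree by degree. Each step divides the coefficient of $u^d$ by $\hbar\ell_d$, which has order one. So $U\in\fG^-$ by (3). Put $\psi=\Ad(U^{-1})\circ\varphi$. For $f\in\Lambda$, the element $\psi(f)$ commutes with $h$, so it is supported at $0$ and equals $f$.

Therefore $\psi$ extends left $K$-linearly to $K\otimes_\Lambda A=D$, and $\psi(ab)=\psi(a)\psi(b)$ for $a\in D$ and $b\in A$. Taking $b\in\Lambda$ gives $\psi(u^d)=r_du^d$ with $r_d\in K$. Taking general $b$ then gives $r_{d+e}=r_d\,r_e(w+\hbar d)$, so $\psi$ is an algebra endomorphism of $D$. By (2) and \eqref{eq:lead}, it agrees with $\delta$ on $u_x$ for $x\in X'$ and on $u_y^{-1}$ for $y\in X''$. Hence $\psi=\delta$, and $U=J$ by Theorem \ref{thm:main}.
\end{proof}

\subsection{Finiteness}
Let $\mathsf q(\bn)=\sum_in_i^2-\sum_{a:i\to j}n_in_j$ be the Tits form.

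\begin{Theorem}\label{thm:finite}
If $\mathsf q(\bn)\ge1$ for all nonzero $\mathbf 0\le\bn\le\bv$, then $\Delta(A)\subset B$. In particular this holds for all Dynkin quivers.
\end{Theorem}

\begin{proof}
The hypothesis excludes loops on the support of $\bv$. Define a second grading, the \emph{height}. All the $w_x$, the masses and $\hbar$ have height one. The heights of the $u_x$ are chosen so that $F'_x$ for $x\in X'$ and $E''_y$ for $y\in X''$ have height one. Then $B$ is graded by height.

Counting factors in \eqref{eq:FMO}, one finds that for $x\in X_i$ in either block, $\delta(E_x)$ has height
\[
1+|Z'_i|-2v'_i+\sum_{a:i\to j}v'_j+\sum_{a:j\to i}v'_j .
\]
This depends only on $i$, so $\delta(A)$ is graded as well. By uniqueness $J$ is homogeneous of height zero, and $\eta=\hbar\log J$ has height one.

Let $b\in B$ be nonzero, homogeneous, and supported on elements of $\cC$ of degree $n>0$. By (C2) for $B$, its height is at least that of $\eu(\gamma)c_\gamma u^\gamma$ for some $\gamma$ in its support, where $\eu$ and $c_\gamma$ are taken for $B$. On $X''$ the vector $\gamma$ is a sum of at least $n/|\bv|$ nested indicator vectors, and on $X'$ it is minus such a sum. The height is additive over these pieces. A piece of size $\bn$ contributes $\mathsf q(\bn)$ plus a linear function of $\bn$, and the linear function vanishes by our normalization. So $b$ has height at least $n/|\bv|$.

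By Lemma \ref{lem:pf}, the coefficient of $\sigma^{-r}$ in $\tau_\sigma\eta_n$ is zero or such an element, of height $r+1$. So $\eta_n$ has order at most
\[
-\max(1,n/|\bv|-1)\le-n/(2|\bv|).
\]
It follows that $\Delta(a)_n=(\exp\{\eta,\cdot\}\,\delta(a))_n$ has negative order for large $n$. Since it lies in $D^+$, it vanishes.
\end{proof}

\begin{Example}\label{ex:jordan}
Take the Jordan quiver with loop mass $m$, no framing, $X'=\{1\}$ and $X''=\{2\}$. Set $\hbar=0$ and $s=w_1-w_2$, and let $E_1,E_2$ denote the operators $E_x$. The algebra $A/\hbar A$ contains $s^2$, $u_1u_2$, $e=E_1+E_2$ and $f=s(E_1-E_2)$. They satisfy
\[
f^2=s^2(e^2-4u_1u_2)+4m^2u_1u_2 .
\]
We have $\delta(E_1)=u_1$ and $\delta(E_2)=(1-m^2/s^2)u_2$. By uniqueness, $\eta$ depends on $w$ only through $s$, so a bracket with $\eta$ lowers the order of these elements by at least two. Taking polynomial parts gives $\Delta(e)=u_1+u_2$, $\Delta(f)=s(u_1-u_2)$ and $\Delta(u_1u_2)=u_1u_2$. The relation now forces
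\[
\Delta(s^2)=s^2-\frac{4m^2u_1u_2}{(u_1-u_2)^2},
\]
expanded in $u_2/u_1$. For $m\neq0$ this series is infinite, and it converges only for $|u_2|<|u_1|$.
\end{Example}

\section{Multiplication of slices}\label{sec:4}

In this section $\hbar=0$, and we drop the reduction modulo $\hbar$ from the notation. Thus $\cY=\Spec B$ is the product of the two Coulomb branches, in its family over the space of masses.

\subsection{Convergence}

\begin{Theorem}\label{thm:conv}
For every compact $\mathsf K\subset\cY$ there is $r>0$ such that
\[
\sum_nr^n\sup_{\mathsf K}|\Delta(a)_n|<\infty\qquad\text{for all }a\in A .
\]
\end{Theorem}

Let $\mathcal U\subset\cY$ be the set of points near which all the series $\sum_n\Delta(a)_n$ converge absolutely and uniformly. Since $\Delta(a)_n(q\cdot y)=q^n\Delta(a)_n(y)$, the theorem shows that small $q$ move any compact set into $\mathcal U$. The sums define a holomorphic map $\mathcal U\to\Spec A$ over the space of masses. It is Poisson because $\Delta$ is the reduction of a homomorphism of quantizations. On each fiber its image is Zariski dense, because $\Delta$ is injective. Taking all masses to be zero gives the map of Theorem \ref{thm:B}.

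\begin{proof}[Proof of Theorem \ref{thm:conv}]
It suffices to treat finitely many generators $a$.

\emph{Step 1: reduction to generic points.} Let $\cY^\circ\subset\cY$ be dense and Zariski open. We claim that there are a compact $\mathsf K'\subset\cY^\circ$ and a constant $c$ with $\sup_{\mathsf K}|b|\le c\sup_{\mathsf K'}|b|$ for all $b\in B$.

Choose a finite surjection $\pi:\cY\to\CC^N$. Choose a polynomial $g\ne0$ such that, over $g\neq0$, the map $\pi$ is an unramified covering with fibers in $\cY^\circ$. Choose a polydisc containing $\pi(\mathsf K)$ whose radii make one monomial of $g$ dominate on the distinguished boundary. Let $\mathsf K'$ be the preimage of this boundary. The coefficients of the characteristic polynomial of $b$ are polynomials on $\CC^N$. On the distinguished boundary they are the elementary symmetric functions of values of $b$ on $\mathsf K'$. The maximum principle bounds them on the polydisc, and the claim follows.

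Let $\mathcal T$ be the variety with coordinates $(w,u,m,z)$ on which all $u_x\ne0$, and $w_x\neq w_y$ for distinct $x,y$ of the same color and block. The map $\mathcal T\to\cY$ is a finite covering over a dense open set. So it suffices to prove the estimate near an arbitrary point $y_0\in\mathcal T$.

\emph{Step 2: the pure twist is analytic.} For $U=\exp(\eta_U/\hbar)\in\GG(B_{0,\cS})$, let $U^\sharp(\sigma,q)$ be the time one flow on $\mathcal T$ of the Hamiltonian $\sum_nq^n\tau_\sigma(\eta_U)_n$. This is a formal power series in $q$, equal to the identity at $q=0$. Fix a radius $\rho$ that is large compared with the coordinates of $y_0$.

The point $(\wt w,\wt u)=J_0^\sharp(\sigma,q)(w,u)$ is determined by the equations
\[
\big(\tau_\sigma q^{\deg}\delta_0(a)\big)(\wt w,\wt u)=\big(\tau_\sigma q^{\deg}\Delta_0(a)\big)(w,u),\qquad a\in A_0,
\]
whose right sides are Laurent polynomials in $q$. For $a\in\Lambda$, they express the $\wt w_x$, translated by $\sigma$ on $X''$, as roots of polynomials. These roots are simple at $q=0$ when $|\sigma|=\rho$. For the elements $a=E_i(t^l)$ of $A_0$, they form an invertible Vandermonde system for the $q^{\deg u_x}\wt u_x$. So $J_0^\sharp$ is holomorphic near $\{|\sigma|=\rho\}\times\{q=0\}\times\{y_0\}$.

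The automorphism $\theta_+$ multiplies each $u_x$ by a monomial in the weights in $\Xi_+$, and their translates do not vanish there. Hence $J_1^\sharp$ is holomorphic there too.

\emph{Step 3: the Birkhoff factorization is analytic.} Work in the Banach space of absolutely convergent Fourier series on $|\sigma|=\rho$. Consider the equation
\begin{equation}\label{eq:RH}
J_1^\sharp(\sigma,q)\big(y+\phi_+(\sigma)\big)=y+\phi_-(\sigma),
\end{equation}
where $\phi_+$ contains only nonnegative powers of $\sigma$, and $\phi_-$ only negative powers. At $q=0$ it reads $\phi_+-\phi_-=0$. By the implicit function theorem it has a solution that is holomorphic in $(q,y)$ near $(0,y_0)$. It also has only one solution in formal power series in $q$.

Birkhoff factorization creates no new moving poles. So by Proposition \ref{prop:pure}, the poles in $\sigma$ of the coefficients of $J^\sharp$ are zeros of forms $\tau_\sigma\ell_d$. These satisfy $|\sigma|\le2\max_x|w_x|<\rho$. Moreover $J^\sharp$ is the identity at $\sigma=\infty$, and the coefficients of $(J_1^+)^\sharp$ are polynomial in $\sigma$. Since $J_1^\sharp=J^\sharp\circ(J_1^+)^\sharp$, the formal solution of \eqref{eq:RH} has $y+\phi_-=J^\sharp(y)$. Consequently
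\[
\sum_nq^n\,\big(\tau_\sigma\Delta(a)_n\big)(y)=\big(\tau_\sigma q^{\deg}\delta(a)\big)\big(y+\phi_-(\sigma)\big)
\]
converges for small $q\neq0$, uniformly for $|\sigma|=\rho$ and $y$ near $y_0$. Each $\tau_\sigma\Delta(a)_n$ is a polynomial in $\sigma$, so its value at $\sigma=0$ is bounded by its maximum on the circle. The Cauchy estimates in $q$ finish the proof.
\end{proof}

\subsection{Comparison with the loop group}
Let the quiver be of type ADE and set all $m_a=0$. We recall the loop group description from \cite[\S2 and Theorem 3.20]{BFN2}, in the conventions of \cite[\S\S2.1, 2.2, 2.6]{MW}. The variety $\Spec A$ is the Beilinson--Drinfeld slice. Its points are loops $g(\zeta)=\mathsf x\,\mathsf a\,\zeta^\mu\mathsf y$, where $\mathsf x\in U^+$, $\mathsf a\in T$ and $\mathsf y\in U^-$ tend to $1$ as $\zeta\to\infty$. The poles of $g$ are bounded by fundamental coweights at the points $z\in Z$.

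Let $v$ be the lowest weight vector of weight $-\Lambda_i$, and let $v_s$ be the next weight vector. Multiply $g$ by the scalar function that makes its matrix coefficients in this representation polynomial. Then
\[
Q_i=\langle v^*|g|v\rangle,\qquad P_i^+=\langle v_s^*|g|v\rangle,\qquad P_i^-=\langle v^*|g|v_s\rangle
\]
satisfy
\[
Q_i=\prod_{x\in X_i}(\zeta-w_x),\qquad\frac{P_i^+}{Q_i}=\pm\sum_{x\in X_i}\frac{E_x}{\zeta-w_x},\qquad\frac{P_i^-}{Q_i}=\pm\sum_{x\in X_i}\frac{F_x}{\zeta-w_x},
\]
with signs depending only on $i$ and $\bv$. The product of $g'$ and $g''$ is the unique point of the slice in $U^+[\zeta]\,g'g''\,U^-[\zeta]$. This projection fixes $Q_i$ and changes $P_i^\pm/Q_i$ by polynomials.

\begin{Theorem}\label{thm:loop}
The map $\Delta$ is the pullback along this product, after acting on the two factors by elements of order at most two of the adjoint torus.
\end{Theorem}

\begin{proof}
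Let $\varphi:A\to B$ be a homomorphism over the masses, with $\varphi(Q_i)=Q_i$ up to terms of positive degree. Solving for roots and residues in $\wh D$ gives coordinates $\wt w_x,\wt E_x,\wt F_x$ of the corresponding point of $\Spec A$. Call $\varphi$ \emph{normalized} if the differences
\[
\wt w_x-w_x,\quad\wt E_x-E'_x\quad(x\in X'),\qquad\wt w_y-w_y,\quad\wt F_y-F''_y\quad(y\in X'')
\]
lie in $\wh D^-$ and have higher degree than the subtracted terms. These coordinates determine $\varphi$, because $E_xF_x$ is a rational function of $w$ and the masses. The map $\Delta$ is normalized, by \eqref{eq:lead}.

There is at most one normalized map. Given two, let $n$ be the least relative degree in which their coordinates differ, and denote the differences in that degree by dots. The images of $E_i(t^l)$ differ in degree $n$ by
\[
\sum_{x\in X'_i}\big(w_x^l\dot E_x+lw_x^{l-1}E'_x\dot w_x\big).
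\]
This lies in $D^+\cap D^-=0$ for all $l$, so $\dot w_x=\dot E_x=0$. The same argument applies to $F_i(t^l)$, with an induction on $l$ as in Lemma \ref{lem:rigid}. This is a contradiction.

It remains to check the loop group product. We have $g''|v\rangle=Q_i''\,\mathsf x''(\zeta)|v\rangle$. The components of $\mathsf x''(\zeta)|v\rangle-|v\rangle$ have positive degree, and they are rational in $\zeta$ and vanish at infinity. Translation replaces $\mathsf x''(\zeta)$ by $\mathsf x''(\zeta-\sigma)$, so for fixed $\zeta$ these components and their derivatives are $O(\sigma^{-1})$. Therefore
\[
\langle v^*|g'g''|v\rangle=Q_i''\,(Q_i'+\cdots),\qquad\langle v_s^*|g'g''|v\rangle=Q_i''\,(P_i'^{+}+\cdots),
\]
where the dots have positive degree and are $O(\sigma^{-1})$. Taking roots and residues near $w_x$ gives the required conditions for $x\in X'$, up to a sign on $E'_x$. The conditions for $y\in X''$ follow in the same way from $\langle v^*|g'=Q_i'\,\langle v^*|\mathsf y'(\zeta)$, with $\zeta-\sigma$ held fixed. The signs depend only on block and color, so they are absorbed by the torus actions.
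\end{proof}

\section{Associators and category $\cO$}\label{sec:5}

\subsection{The associator}
We return to general $\hbar$ and allow any number of blocks. For a bracketing $t$ of consecutive blocks, let $\delta_t$ be the map $\delta$ for those blocks. Define $J_t=1$ if $t$ is a single block, and
\begin{equation}\label{eq:Jt}
J_{(t',t'')}=J_{t'}\,J_{t''}\cdot\delta_{t'}\delta_{t''}(J),
\end{equation}
where $J$ is the twist for the two blocks obtained by merging $t'$ and merging $t''$. For a bracketing $t$ of all the blocks, the iterated coproduct is
\[
\Delta_t=\Ad(J_t)\circ\delta .
\]
All these series are supported in translates of the monoid $\cC$ for the finest decomposition, so the compositions converge in $\wh D$. By Theorem \ref{thm:main} we have $\Delta_t(A)\subset\wh B$. By Lemma \ref{lem:delta} we have $J_t\in\GG(B_\cS)$.

\begin{Theorem}\label{thm:assoc}
For three blocks, $\Phi=J_{(1,(2,3))}\,J_{((1,2),3)}^{-1}$ lies in $\GG(B)$, and
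\[
(1\otimes\Delta)\Delta=\Ad(\Phi)\circ(\Delta\otimes1)\Delta .
\]
We have $\Phi=1$ if one block is empty. For four blocks,
\[
(1\otimes1\otimes\Delta)(\Phi)\cdot(\Delta\otimes1\otimes1)(\Phi)=(1\otimes\Phi)\cdot(1\otimes\Delta\otimes1)(\Phi)\cdot(\Phi\otimes1).
\]
\end{Theorem}

\begin{proof}
Both twists conjugate $\delta(A)$ into $\wh B$, which lies in $\wh D^+$ for each $\partial_j$. By Lemma \ref{lem:rigid}, $\Phi\in\fG^+$ for both $\partial_2$ and $\partial_3$. Since $\hbar\log\Phi\in\wh B_\cS$, Lemma \ref{lem:pf}(b) gives $\Phi\in\GG(B)$.

The intertwining property holds by definition. If one block is empty, the two twists coincide. Finally, by \eqref{eq:Jt}, each of the five factors in the pentagon equals $J_{t'}J_t^{-1}$, where $t\to t'$ is the corresponding rebracketing. Both sides telescope to $J_{(1,(2,(3,4)))}\,J_{(((1,2),3),4)}^{-1}$.
\end{proof}

\begin{Remark}
Let each block be a single element of $X$ or $Z$. Then $B=R[w_x][u_x^{\pm1}]$ is the algebra of differential operators on a torus. So each ordering of $X\sqcup Z$ and each bracketing embeds $A$ in a ring of formal differential operators, with no denominators.
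\end{Remark}

\subsection{Tensor products}
Set $\hbar=1$ and fix complex values of the edge masses. Put $p=\sum_xw_x$. Given $\bv$, $\bw$ and values of the framing masses, consider the $A(\bv,\bw)$-modules $M$ with the following two properties:
\begin{itemize}
\item $p$ acts locally finitely on $M$;
\item for each real $c$, the generalized eigenspaces whose eigenvalues have real part at most $c$ span a finite-dimensional space.
\end{itemize}
Let $\cO$ be the direct sum of these categories over all $\bv$, $\bw$ and framing masses.

The characters of $\Lambda$ are the $I$-colored multisets of complex numbers of size $\bv$. The \emph{Gelfand--Tsetlin character} $\chi(M)$ is the formal sum of these multisets, weighted by the dimensions of the generalized eigenspaces. We multiply multisets by taking their union.

\begin{Theorem}\label{thm:O}
The coproduct $\Delta$ and the associator $\Phi$ make $\cO$ a monoidal category with exact tensor product, and $\chi(M'\otimes M'')=\chi(M')\chi(M'')$.
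\end{Theorem}

\begin{proof}
An element of $B$ with block exponents $(\kappa_1,\dots,\kappa_k)$ lowers the eigenvalue of $p$ in the $j$th factor by $\kappa_j$. So it kills a given vector of $M^1\otimes\dots\otimes M^k$ unless all $\kappa_j$ are below some bound. On a series in $\wh B$ the sum $\sum_j\kappa_j$ takes finitely many values. Hence only finitely many terms of the series act nontrivially on a given vector, and $\wh B$ acts on the tensor product.

The twist $J$ commutes with $p$, so $\Delta(p)=p'+p''$ and $M'\otimes M''\in\cO$. The unit object is $\CC$, with $\bv=\bw=\mathbf 0$. Theorem \ref{thm:assoc} gives the associativity constraint and the pentagon and triangle axioms.

For $f\in\Lambda$, the operator $\Delta(f)-f$ strictly lowers the eigenvalue of $p''$. So $\Delta(\Lambda)$ acts triangularly, with diagonal part given by the inclusion $\Lambda\subset\Lambda'\otimes\Lambda''$. This gives the character formula.
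\end{proof}

\appendix
\section{Pure gauge theory}\label{sec:A}

We prove Proposition \ref{prop:pure}. The homomorphism $\Delta_0$ is the Toda coproduct of \cite{FKPRW}, in our normalization, but we need its twist. The argument is a version of Sklyanin's separation of variables \cite{Skl}, and \eqref{eq:abrr} below is an equation of the type studied in \cite{ABRR}.

The algebra $A_0$ is a tensor product over the vertices, and we can multiply the twists for the individual vertices. So we assume that there is one vertex. If $X'$ or $X''$ is empty, we take $J_0=1$. From now on both are nonempty.

\subsection{Identities in one block}
In a single nonempty block, put
\[
Q=\prod_x(\zeta-w_x),\qquad P^+=\{Q,E\},\qquad P^-=\{F,Q\},\qquad H(t)=\prod_x\frac1{(t-w_x)(w_x-t-\hbar)} .
\]
Here $E=E(1)$ and $F=F(1)$. With $Q_x=Q/(\zeta-w_x)$, we have $P^+=\sum_xQ_xE_x$ and $P^-=\sum_xQ_xF_x$. From the definitions,
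\begin{gather}
\{E(g),h\}=E(tg),\qquad\{h,F(g)\}=F(tg),\label{eq:a1}\\
\{P^+,h\}=\zeta P^+-QE,\qquad\{h,P^-\}=\zeta P^--FQ.\label{eq:a2}
\end{gather}

For $x\neq y$ we have $E_xF_y=F_yE_x$. The residues of $H$ at $w_x$ and $w_x-\hbar$ are $-E_xF_x/\hbar$ and $F_xE_x/\hbar$. Hence
\begin{equation}\label{eq:a3}
\{E(f),F(g)\}=-\sum_{\text{poles of }H}\Res\,fgH .
\end{equation}
Since $H=O(t^{-2})$, we get $[E,F]=0$, and $\{E(t),F\}=\{E,F(t)\}$ is a scalar.

For $x\neq y$ we have $(w_x-w_y+\hbar)E_xE_y=(w_x-w_y-\hbar)E_yE_x$. This gives the first of the identities
\begin{equation}\label{eq:a4}
[E,P^+]=0,\qquad[F,P^-]=0 .
\end{equation}
The second follows by the automorphism $w\mapsto-w$, $u\mapsto u^{-1}$, which exchanges $E_x$ and $F_x$.

We also have
\begin{align}
[Y,E(t)]&=\zeta[Y,E]-\hbar YE&&\text{for }Y\in\{Q,P^-\},\label{eq:a5}\\
[F(t),Y]&=\zeta[F,Y]-\hbar FY&&\text{for }Y\in\{Q,P^+\}.\label{eq:a6}
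\end{align}
For $Y=Q$ these follow from $w_xQ_x=\zeta Q_x-Q$. For $Y=P^\mp$, take the commutator of the first case with $F$ or $E$ respectively.

\begin{Lemma}\label{lem:gen}
The algebra $A_0[\hbar^{-1}]$ is generated by $\Lambda[\hbar^{-1}]$, $E$ and $F$.
\end{Lemma}

\begin{proof}
By \eqref{eq:a1} we obtain all $E(g)$. Extend $g_1(t_1)\cdots g_n(t_n)\mapsto E(g_1)\cdots E(g_n)$ linearly, and apply it to
\[
f(t_1,\dots,t_n)\prod_{a<b}(t_a-t_b)(t_b-t_a-\hbar)
\]
with $f$ symmetric. The terms in which an index $x$ is repeated vanish, and the others add up to $n!\,\M_n^+(f)$. Such $f$ span all dressings over $\Lambda$. The negative FMOs follow by symmetry.
\end{proof}

\subsection{Proving Proposition \ref{prop:pure}}
Put
\[
\mathsf H=h-F'E'',\qquad\mathsf T=Q'Q''+P'^-P''^+ .
\]
By \eqref{eq:a2} and \eqref{eq:a4}, both $\{h,\mathsf T\}$ and $\{F'E'',\mathsf T\}$ equal $P'^-Q''E''-F'Q'P''^+$. So $[\mathsf H,\mathsf T]=0$. Since $[E,F]=0$ in each block, we also have
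\begin{equation}\label{eq:a7}
\{E',\mathsf H\}=E'(t),\qquad\{\mathsf H,F''\}=F''(t).
\end{equation}

Define $J_0=\exp(\eta_0/\hbar)$ by
\begin{equation}\label{eq:abrr}
J_0\,h\,J_0^{-1}=\mathsf H .
\end{equation}
In degree $n$, this equation expresses $\{(\eta_0)_n,h\}$ through brackets of terms of lower degree. The operator $\{\cdot,h\}$ multiplies $u^d$ by the admissible form $\ell_d$. By Lemma \ref{lem:ore}, there is a unique solution $J_0\in\GG(B_{0,\cS})$. It does not involve the masses, and its moving poles are as stated. The first term is
\[
(\eta_0)_1=-\sum_{x\in X',\,y\in X''}\frac1{w_y-w_x+\hbar}\,F'_xE''_y .
\]

Write $\wt b=J_0^{-1}bJ_0$. The element $\wt{\mathsf T}$ commutes with $h$, so it equals its term of degree zero, $Q=Q'Q''$.

Next write $\wt{E'}=\sum_dr_du^d$. By \eqref{eq:a7}, conjugating $E'(t)$ gives $\sum_d\ell_dr_du^d$. The identity \eqref{eq:a5} for the first block holds with $Y=\mathsf T$, by linearity. Conjugate it by $J_0^{-1}$ and write $Q^d$ for $Q$ evaluated at $w+\hbar d$. Whenever $r_d\neq0$, we obtain
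\[
(\zeta-\ell_d)(Q-Q^d)=\hbar Q .
\]
So $\ell_d$ is a root of $Q$, which forces $d=\eps_x$ for some $x\in X$. Hence $\wt{E'}$ has only terms of degrees $0$ and $1$. By \eqref{eq:a3} with $g(t)=1/(w_y-t)$ and the residue theorem,
\[
\wt{E'}=E'+\{E',(\eta_0)_1\}=E'+\sum_{y\in X''}H'(w_y)E''_y=\delta_0(E).
\]
Here $H'$ is the function $H$ of the first block.

Similarly, \eqref{eq:a6} gives $(\zeta+\ell_d)(Q^d-Q)=\hbar Q^d$ on the support of $\wt{F''}$. This forces $d=-\eps_x$, and so
\[
\wt{F''}=F''+\{F'',(\eta_0)_1\}=F''+\sum_{x\in X'}H''(w_x-\hbar)F'_x=\delta_0(F).
\]

We have shown that $\Delta_0(Q)=\mathsf T$, $\Delta_0(E)=E'$ and $\Delta_0(F)=F''$. By Lemma \ref{lem:gen}, $\Delta_0(A_0)\subset B_0[\hbar^{-1}]\subset D^+$. On the other hand, $\Delta_0(A_0)\subset\wh B_{0,\cS}$ by Lemma \ref{lem:delta}. Lemma \ref{lem:pf} now gives $\Delta_0(A_0)\subset B_0$. \qed

\end{document}
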